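\documentclass[a4paper,10pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\def\R{{\mathbb R}}
\def\div{\operatorname{div}}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\sP}{\mathsf P}
\newcommand{\sR}{\mathsf R}
\newcommand{\db}{\bar\partial}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Global exact controllability for the $2$ and $3$-d compressible Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that boundary controls can drive smooth initial states of arbitrary size of the isentropic Euler equations exactly to any constant state, including rest. The result covers all smooth data with positive density in dimension $2$ for $\gamma>1$, and in dimension $3$ for $\gamma\ge2$. In dimension $3$ with $1<\gamma<2$, one component of the initial vorticity has to vanish. The control time does not depend on the initial state, and it is optimal for a ball and a sonic or supersonic target. The controlled solution is smooth except for one strong shock, which sweeps the domain before the initial state can develop a singularity. The main step is a stability estimate for this shock in the limit of infinite Mach number.
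\end{abstract}

\section{Introduction}

Let $\Omega$ be a smooth bounded domain of $\R^d$, $d\in\{2,3\}$, filled with an inviscid isentropic gas:
\begin{equation}\label{Euler}
\left\{\begin{array}{ll}
\partial_t\rho+\div(\rho u)=0&\text{ in }(0,T)\times\Omega,\\
\partial_t(\rho u)+\div(\rho u\otimes u)+\nabla p(\rho)=0&\text{ in }(0,T)\times\Omega.
\end{array}\right.
\end{equation}
The pressure is $p(\rho)=\kappa\rho^\gamma$ with $\kappa>0$ and $\gamma>1$, and $c=\sqrt{p'(\rho)}$ is the sound speed. The case $d=\gamma=2$ is the shallow water system. As in the work of Ervedoza, Glass and Guerrero \cite{EGG} on viscous gases, the whole boundary is controlled. Thus no boundary condition is written, and the controls are read from the traces of the solution.

By a \emph{piecewise smooth solution} we mean a weak solution with positive density that is $C^\infty$ up to each side of a smooth hypersurface of space-time, this hypersurface being a Lax shock: the gas crosses it with a relative normal speed that is supersonic upstream and subsonic downstream. Such solutions are entropy solutions.

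When $d=3$ and $\gamma<2$, and only in that case, we assume that
\begin{equation}\label{H}
u_0=\nabla\psi+\beta e\quad\text{for some }\psi,\beta\in C^\infty(\overline\Omega)\text{ and some constant unit vector }e.
\end{equation}
Locally, this says that $e\cdot\operatorname{curl}u_0=0$. It allows potential flows, planar flows and axisymmetric flows without swirl, with an arbitrary density.

\begin{theorem}\label{Thm-Main}
Let $\overline\rho>0$, $\overline u\in\R^d$ and $\overline c=c(\overline\rho)$. Let $L_0$ be the width of a slab that contains $\Omega$ and is orthogonal to $\overline u$ (any slab containing $\Omega$ if $\overline u=0$), and let
\begin{equation}\label{Time}
T>\frac{L_0}{|\overline u|+\overline c}.
\end{equation}
Let $(\rho_0,u_0)\in C^\infty(\overline\Omega)$ with $\rho_0>0$ on $\overline\Omega$. If $d=3$ and $\gamma<2$, assume \eqref{H}. Then \eqref{Euler} has a piecewise smooth solution, with a single shock, such that
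\[
(\rho,u)(0)=(\rho_0,u_0),\qquad(\rho,u)(T)=(\overline\rho,\overline u)\qquad\text{in }\Omega.
\]
\end{theorem}

There is no smallness assumption, and $T$ is independent of the initial state. If the final constant is left free, any positive time is enough.

\begin{theorem}\label{Thm-Sweep}
Let $(\rho_0,u_0)$ be as in Theorem \ref{Thm-Main}, and let $T>0$ and $\Lambda>0$. There is a piecewise smooth solution of \eqref{Euler}, with a single shock, that starts from $(\rho_0,u_0)$ and, for $t$ near $T$, is a constant state with $c\ge\Lambda$ and $|u|\ge\Lambda$.
\end{theorem}

Neither theorem holds for classical solutions. Indeed, an initial state that contains a steep enough compression wave blows up inside the domain of determinacy of $\Omega$, whatever the controls. The waiting time in Theorem \ref{Thm-Main} is also necessary.

\begin{proposition}\label{Prop-Time}
Let $\Omega$ be a ball of diameter $L_0$. If a piecewise smooth solution reaches $(\overline\rho,\overline u)$ at time $T$ from a smooth state that nowhere takes this value, then
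$T\ge L_0/(\max(|\overline u|,\overline c)+\overline c)$.
\end{proposition}

For a ball, \eqref{Time} is therefore optimal when $|\overline u|\ge\overline c$, and within a factor $2$ of the optimum otherwise.

For incompressible perfect fluids, global exact controllability was proved by Coron \cite{Coron} in dimension $2$ and by Glass \cite{Glass3d} in dimension $3$. For the incompressible Navier-Stokes equations with no-slip walls it is the subject of the recent preprints \cite{HuangLiuZhuo,LLWZ}. Theorem \ref{Thm-Main} is a compressible counterpart of \cite{Coron,Glass3d}, with controls on the whole boundary. For viscous gases, the results of \cite{EGGP,EGG,ErvedozaSavel,Molina,Tao} are local. In particular, \cite{EGG} treats data close to a constant state with $\overline u\ne0$, in a time governed by $|\overline u|$. The question of global controllability for compressible Euler or Navier-Stokes flows is raised in \cite{KSV}.

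The boundary controllability results that we know for the compressible Euler equations are one-dimensional. They concern classical solutions \cite{LiRao}, transfers between steady states \cite{GugatLeugering}, and entropy solutions with initial data of small variation \cite{Glass07,Glass14,ZhuoLiuHuang}. In dimension $3$, Nersisyan \cite{Nersisyan} obtained approximate controllability with a finite-dimensional distributed force.

Our proof uses several earlier ideas. Sending a strong shock through the domain is the device of Horsin \cite{Horsin} and Glass \cite{Glass07,Glass14} in dimension $1$. Exchanging space and time to build a solution is the method of Li and Rao \cite{LiRao}. The regime that we use is the thin shock layer of hypersonic aerodynamics \cite{HayesProbstein}; see \cite{HuLiZhang} for a related one-dimensional piston problem. Local existence of shock fronts is due to Majda \cite{Majda} and M\'etivier \cite{Metivier}. Their theory does not provide the lifespan that we need, because the shock has to cross large variations of the density, and its uniform stability degenerates as it gets stronger. Our main contribution is an estimate that survives this degeneration. It starts from Blokhin's reduction to a wave equation with a second order boundary condition (see \cite{BlokhinTrakhinin}) and uses a separating multiplier in the sense of Leray \cite{Leray}. We combine it with an approximate solution of high order, in the manner of Gu\`es \cite{Gues}.

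\medskip
\noindent{\it Outline.} Section \ref{Sec-Strategy} explains the construction and introduces the small parameter. An approximate solution is built in Section \ref{Sec-Approx}, and its stability is proved in Section \ref{Sec-Stab}. The results above are deduced in Section \ref{Sec-Proof}. Section \ref{Sec-Further} lists open cases, and Appendix \ref{App} derives the equations of the perturbation.

\section{General strategy}\label{Sec-Strategy}

\subsection{Main steps of the proof}

We place a very dense gas outside $\Omega$ and launch it at a speed $\eta^{-\gamma}$, where $\eta$ is small. It acts as a piston. The shock in front of it multiplies the density of the initial gas by a factor of order $\eta^{-2}$, and this gas is carried out of $\Omega$ in a thin layer. The piston is hypersonic, so the sound waves emitted into it leave $\Omega$ as well. What remains is exactly a constant state, which gives Theorem \ref{Thm-Sweep}. Explicit smooth waves then lead to the target.

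Two difficulties arise. First, the pressure on the piston is proportional to the density that it meets, so it varies by a large factor, and the resulting waves could break. We avoid this by solving the equations sideways from the shock. If the shock accelerates enough, both Riemann invariants are monotone and the sideways solution is global. This solution determines the initial state of the piston.

Second, the flow has to be stable under multidimensional perturbations. We show that they grow at most like a power of $1/\eta$. In the variables introduced below, a displacement $\chi$ of the front obeys a wave equation whose speed is close to $c/\sqrt\gamma$. This speed is subsonic, which yields a positive acoustic energy. However, the displacement also injects a tangential velocity of size $\eta^{-1}\nabla\chi$ into the layer, and this velocity acts as a source of sound. We split the source in two. One part oscillates across the layer and is removed by a change of unknowns. The other part is more regular than expected, thanks to the wave equation for $\chi$.

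\subsection{The rescaled problem}\label{Subsec-Scaling}

Multiplying $\rho$ by a constant, we take $\kappa=1$. A prime on a vector denotes its last $d-1$ components. If $\gamma\ge2$ we set $\psi=0$. If $\gamma<2$, then \eqref{H} holds, and we may assume $e=e_1$. (For $d=2$, extend $u_0$ and take for $\psi$ a primitive of its second component with respect to $x_2$.)

We extend the data to $\R^d$ so that $\rho_0>0$, the functions $\rho_0-1$, $u_0$, $\psi$ have compact support, and $u_0'=\nabla_{x'}\psi$ everywhere if $\gamma<2$. After a translation, these supports and $\overline\Omega$ lie in a slab $\{3<x_1<\ell\}$. We make the data periodic in $x'$, with a large period, and set $t_1=\ell+1$. Let $(\rho^\flat,u^\flat)$ be the corresponding smooth solution, on a time interval so short that it equals $(1,0)$ outside a compact subset of the slab.

Denoting the original variables by tildes, we set
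\begin{equation}\label{Scaling}
\tilde t=\eta^\gamma t,\quad\tilde x_1=t+\eta x,\quad\tilde x'=\eta y=:Y,\qquad\tilde\rho=\eta^{-2}\rho,\quad\tilde u=\eta^{-\gamma}e_1+\eta^{1-\gamma}u.
\end{equation}
This transformation preserves the Euler equations. We work on $0\le t\le t_1$ and look for a shock $x=\varphi(t,y)$, to the right of which the state is
\[
\rho_-=\eta^2\rho^\flat(\eta^\gamma t,t+\eta x,\eta y),\qquad u_-=-\eta^{-1}e_1+\eta^{\gamma-1}u^\flat(\eta^\gamma t,t+\eta x,\eta y).
\]
With $\langle\nabla\varphi\rangle=(1+|\nabla_y\varphi|^2)^{1/2}$, the normal to the shock and the relative upstream speed are
\[
n=\frac{(1,-\nabla_y\varphi)}{\langle\nabla\varphi\rangle},\qquad w=\frac{\partial_t\varphi}{\langle\nabla\varphi\rangle}-u_-\cdot n.
\]
The Rankine-Hugoniot conditions for the state $(\rho,u)$ on the left read
\begin{equation}\label{RH}
\rho^\gamma-\rho_-^\gamma=\rho_-w^2\Big(1-\frac{\rho_-}{\rho}\Big),\qquad u=u_-+(w-U)n,\qquad U=\frac{\rho_-w}{\rho}.
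\end{equation}
When $\eta w$ is close to $1$, the first relation gives $\rho$ as a smooth function of $(\eta^{-2}\rho_-,\eta w)$. This function differs from $(\rho_-w^2)^{1/\gamma}$ by $O(\eta^2)$, together with all its derivatives.

\medskip
\noindent{\bf Notations.} The left side of the shock will be described by coordinates $(t,z,y)$ with $z\le0$. Let $\X$ be the algebra of families $f_\eta(t,z,Y)$ of smooth functions for which every derivative
$\partial_t^i\partial_Y^\alpha(\eta\partial_z)^kf_\eta$
is bounded on $\{0\le t\le t_1,\ z\le0\}$, uniformly for small $\eta$. In identities between functions, $O(\eta^k)$ denotes an element of $\eta^k\X$. We set
\[
D_0=\partial_t-\eta\partial_z.
\]
If $f(t,Y)\in\X$ is constant for $t\le2$, we extend it by this constant to $t<0$ and put $f^\sharp=f(t+z/\eta,Y)$. Then $f^\sharp\in\X$ and $D_0f^\sharp=0$. The symbols $\nabla$, $\div$ and $\Delta$ applied to the flow refer to the variables $(x,y)$. Once $z$ is introduced, $\partial_t$, $\nabla_y$, $\nabla_Y$ and $\Delta_y$ are taken at fixed $z$. Constants, including those in $\lesssim$, never depend on $\eta$.

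\section{Construction of an approximate solution}\label{Sec-Approx}

\begin{proposition}\label{Prop-Approx}
Let $N\ge2$. For small $\eta$, there exist a smooth front $\varphi_a\in\X$, a smooth state $(\rho_a,u_a)$ on $\{0\le t\le t_1,\ x\le\varphi_a\}$, and coordinates $x=X(t,z,Y)$, $z\le0$, on this set, with the following properties.
\begin{enumerate}
\item The functions $X_z>0$, $1/X_z$, $\partial_tX$, $\nabla_YX$, $\rho_a$, $1/\rho_a$, $u_a$, $\partial_z\rho_a$, $\partial_zu_a$ and $\partial_z\div u_a$ belong to $\X$. Moreover $u_a'=O(\eta)$, and the material derivative along $u_a$ is $D_0+u_a'\cdot\nabla_y$.
\item The Euler equations and \eqref{RH} hold up to errors $O(\eta^N)$, and $\eta w=1+O(\eta)$.
\item The state is constant for $x\le-C$. Near $\{t=x=0\}$ it is constant and forms an exact planar shock with $(\rho_-,u_-)$.
\item The function $b(t,Y)=Uw$, computed from \eqref{RH} on the front $\varphi_a$, belongs to $\X$ and is constant for $t\le2$. With $c_a=c(\rho_a)$,
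\begin{equation}\label{Subsonic}
C^{-1}\le b(t,Y)\le\gamma^{-1}c_a^2(t,z,Y)+C\eta\qquad\text{for all }z\le0.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
{\it The front.} We take
\[
\varphi_a=\varphi_0(t)+\eta^{\gamma-1}\psi(t,Y).
\]
Here $\varphi_0$ vanishes for $t\le2$, its second derivative is nonnegative and supported in $[2,t_1]$, and this derivative equals a large constant on $[3,\ell]$. For $t\notin[3,\ell]$ the front lies in the region where $(\rho^\flat,u^\flat)=(1,0)$. Hence \eqref{RH} defines a pressure $p_\Gamma$ and a velocity $u_\Gamma$ on the front for all $t\in\R$. They are constant for $t\le2$ and for $t\ge t_1$. We have $\eta w=1+O(\eta)$ and
\[
p_\Gamma=\rho_0(t,Y)+O(\eta),\qquad u_\Gamma'=\eta^{\gamma-1}\big(u_0'-\nabla_Y\psi\big)(t,Y)+O(\eta^\gamma)=O(\eta).
\]
The last equality is the only place where \eqref{H}, or the condition $\gamma\ge2$, is used.

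Let $c_\Gamma$ be the sound speed associated with $p_\Gamma$. Outside $[3,\ell]$, it is a smooth function of $\eta\,\partial_t\varphi_0$. So, if the constant above is large enough and $\eta$ is small,
\begin{equation}\label{Monotone}
\partial_t\Big(\partial_t\varphi_a\pm\frac{2c_\Gamma}{\gamma-1}\Big)\ge0\qquad\text{for all }(t,Y).
\end{equation}

\medskip\noindent
{\it The equations.} Write $\tau(p)=p^{-1/\gamma}$. We seek $\rho_a=1/\tau(p)$ and $u_a=(D_aX,\eta\xi)$, where $D_a=D_0+\eta^2\xi\cdot\nabla_Y$. Then $D_a$ is the material derivative, and the Euler equations become
\begin{equation}\label{Lagr}
\left\{\begin{array}{ll}
D_aM+\eta^2M\div_Y\xi=0,\qquad&\partial_zX=M\tau(p),\\[2pt]
\partial_zp+MD_a^2X=0,&D_a\xi+\tau(p)\nabla_Yp-M^{-1}\partial_zp\,\nabla_YX=0.
\end{array}\right.
\end{equation}
On $z=0$ we prescribe
\begin{equation}\label{LagrBC}
X=\varphi_a,\qquad p=p_\Gamma,\qquad\xi=\eta^{-1}u_\Gamma',\qquad M=M_\Gamma:=\eta^{-1}\rho_-w\langle\nabla\varphi_a\rangle.
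\end{equation}
These data belong to $\X$, and $M_\Gamma=1$ for $t\le2$. Together with $\partial_zX=M\tau$, they give $D_aX=\partial_t\varphi_a+u_\Gamma'\cdot\nabla_y\varphi_a-U\langle\nabla\varphi_a\rangle$ on $z=0$. This is the first component of $u_\Gamma$, so \eqref{RH} follows.

We call \emph{reduced system} the one obtained from \eqref{Lagr} by replacing $D_a^2X$ with $\partial_t^2X$, replacing $D_a$ with $D_0$ elsewhere, and dropping $\eta^2M\div_Y\xi$. The two systems differ by $O(\eta)$ when $M,\xi,p,\partial_zp$ and the first derivatives of $X$ belong to $\X$.

\medskip\noindent
{\it The leading term.} For each $Y$, we solve
\[
\partial_m\widehat X=\tau(\widehat p),\qquad\partial_m\widehat p+\partial_t^2\widehat X=0,\qquad(\widehat X,\widehat p)|_{m=0}=(\varphi_a,p_\Gamma),
\]
for $t\in\R$, with $-m$ as the evolution variable. The Riemann invariants $r_\pm=\partial_t\widehat X\pm2c/(\gamma-1)$ satisfy $(-\partial_m\mp\lambda\partial_t)r_\pm=0$, where $\lambda=1/(\rho c)$ is a decreasing function of $r_+-r_-$. As in \cite{Lax}, their derivatives $\alpha_\pm=\partial_tr_\pm$ solve
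\[
(-\partial_m\mp\lambda\partial_t)\alpha_\pm=|\lambda'|\,\alpha_\pm(\alpha_\mp-\alpha_\pm).
\]
By \eqref{Monotone}, both stay between $0$ and the largest of their values on $m=0$. The functions $r_\pm$ keep their ranges, and $-\partial_m(r_+-r_-)=\lambda(\alpha_++\alpha_-)\ge0$. So the density stays in a compact subset of $(0,\infty)$, and the solution is smooth for all $m\le0$. It also exists for $0\le m\le1/C$. On bounded sets, all its derivatives in $(t,m,Y)$ are bounded uniformly in $\eta$.

The invariant $r_+$ has its final value for $t\ge t_1-|m|\min\lambda$, and $r_-$ has its initial value for $t\le2+|m|\min\lambda$. These two values do not depend on $Y$. Hence the state is constant on $\{0\le t\le t_1,\ m\le-C\}$. It is also constant near $t=m=0$. We now set
\[
M_0=M_\Gamma^\sharp,\qquad m=z+\eta\int_0^{t+z/\eta}(M_\Gamma(t',Y)-1)\,dt',\qquad(X_0,p_0)=(\widehat X,\widehat p)(t,m,Y).
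\]
Then $\partial_zm=M_0$ and $m=z+O(\eta)$.

Let $\X_0$ be the set of elements of $\X$ that vanish for $z\le-C$ and for $t+|z|\le1/C$, for some $C$. In the variables $(t,t+z/\eta,Y)$, the class $\X$ consists of the functions with uniformly bounded derivatives, and $D_0$ is the derivative in the first variable. Consider an equation $D_0f=g$ with $g\in\X_0$, with zero initial value, and with a boundary value in $\X$ that vanishes near $t=0$. By direct integration, its solution belongs to $\X_0$. We define $\xi_0$ in this way from the last reduced equation. Then $(M_0,X_0,p_0,\xi_0)$ solves \eqref{Lagr} up to errors in $\eta\X_0$, and \eqref{LagrBC} up to errors $O(\eta)$ that vanish near $t=0$.

\medskip\noindent
{\it Corrections.} Consider the reduced system linearized at the leading term, with sources in $\X_0$ and with boundary data in $\X$ that vanish near $t=0$. We claim that it has a solution such that
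\begin{equation}\label{Increment}
\dot X\in\X,\qquad\dot M,\ \dot\xi,\ \dot p,\ \partial_z\dot p,\ \partial_t\dot X,\ \partial_z\dot X\in\X_0.
\end{equation}
The system is triangular. First, $\dot M$ is given by a transport equation. Next,
\[
\partial_z\dot X-M_0\tau'(p_0)\dot p\in\X_0,\qquad\partial_z\dot p+M_0\partial_t^2\dot X\in\X_0
\]
are prescribed. We extend this problem to $t\in\R$, so that the sources and the data have bounded support and vanish near $t=z=0$, and so that the coefficients are constant for $z\le-C$. It is a hyperbolic system for $(\partial_t\dot X,\dot p)$ in the direction $-z$, with energy density $|\partial_t\dot X|^2+|\tau'(p_0)|\dot p^2$. The energy estimate involves $\partial_zp_0$ but not $\partial_zM_0$, so it is uniform in $\eta$. It bounds all derivatives in $(t,Y)$ on bounded intervals of $z$, and the equations then bound the derivatives in $z$.

By finite speed of propagation, the solution vanishes near $t=z=0$. For $z\le-C$, the pair $(\partial_t\dot X,\dot p)$ is a sum of two free travelling waves with compactly supported profiles. It therefore vanishes on $0\le t\le t_1$ for $z\le-C'$. Finally, $\dot\xi$ solves a transport equation with source in $\X_0$. This proves \eqref{Increment}.

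Suppose that the errors are $O(\eta^k)$ with $k\ge1$. We add the increment, of size $\eta^k$, that cancels them in this linearized system. The new errors belong to $\eta^{k+1}\X_0$, because the linearization of \eqref{Lagr} at the current approximation differs from the one we inverted by $O(\eta)$. After finitely many steps we obtain items 1--3. The bound on $\partial_z\div u_a$ follows from $\div u_a=-D_a\log\rho_a+O(\eta^N)$. For item 4, \eqref{RH} gives $b=c_\Gamma^2/\gamma+O(\eta^2)$, and we saw that the sound speed of the leading term does not decrease as $m$ decreases.
\end{proof}

\section{Stability estimates}\label{Sec-Stab}

Let $(\rho,u,\varphi)$ be a piecewise smooth solution on $[0,t_*]$, $t_*\le t_1$, that equals $(\rho_-,u_-)$ to the right of the shock and has the same initial value as $(\rho_a,u_a,\varphi_a)$. We extend $(\rho_a,u_a)$ smoothly across $x=\varphi_a$, with derivatives bounded by powers of $1/\eta$. With the enthalpy $h=c^2/(\gamma-1)$, we define
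\[
\chi=\varphi-\varphi_a,\qquad q=h-h_a,\qquad v=u-u_a,
\]
the last two differences being taken at the same point $(t,x,y)$, $x\le\varphi$. We express them in the coordinates
\begin{equation}\label{Coord}
x=X(t,z,\eta y)+\chi(t,y),\qquad z\le0.
\end{equation}
By finite speed of propagation, $(q,v,\chi)$ vanishes near $\{t=z=0\}$, and $(q,v)$ vanishes for $z\le-C$ as long as $|\chi|\le1$. All integrals in $z$ may thus be restricted to $[-C,0]$.

We write $\db=(\partial_t,\nabla_y)$ for the tangential derivatives and $\partial=(\db,\partial_z)$. At time $t$, we use the norms
\[
\norm f_k=\sum_{|\alpha|\le k}\norm{\db^\alpha f(t)}_{L^2_{z,y}},\qquad|f|_{k,\sigma}=\sum_{|\alpha|\le k}\norm{\db^\alpha f(t)|_{z=0}}_{H^\sigma_y},\qquad[f]_k^2=\int_0^t|f|_{k,0}^2.
\]
We fix $s\ge10$ and set
\[
\cN(t)=\sum_{|\alpha|\le s}\Big(\sup_{[0,t]}\norm{\partial^\alpha(q,v)}_0+[\partial^\alpha(q,v)]_0\Big)+[\chi]_{s+1}.
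\]

\begin{theorem}\label{Thm-Stab}
There is an exponent $K$, independent of $N$, with the following property. For each $N$ there is $C$ such that, for small $\eta$, we have $\cN(0)\le C\eta^{N-K}$ and
\[
\cN(t_*)\le\eta^{K+1}\quad\Longrightarrow\quad\cN(t_*)\le C\eta^{-K}\big(\eta^N+\cN(t_*)^2\big).
\]
\end{theorem}

The proof occupies the rest of this section. We first write the equations and define an acoustic norm $A$. We then estimate the front and the velocity in terms of $A$, and finally estimate $A$ itself.

\subsection{The equations of the perturbation}

The symbol $\sP_k$ denotes any differential operator in $\db$, of order at most $k$, with coefficients in $\X$. Let $\omega=(q,v,\chi,\db\chi)$. A smooth function $G(t,z,y,\omega)$, defined for $|\omega|$ less than a power of $\eta$, is called \emph{moderate} if it and each of its derivatives are bounded by powers of $1/\eta$, with exponents independent of $N$. The symbol $\sR_k$ denotes any finite sum of terms
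\[
G\,\partial^{\alpha_1}\omega\cdots\partial^{\alpha_j}\omega\quad(j\ge2)\qquad\text{or}\qquad\eta^NG\,\partial^{\alpha_1}\omega\cdots\partial^{\alpha_j}\omega\quad(j\ge0),
\]
with $G$ moderate, $|\alpha_i|\le k$ and $\sum|\alpha_i|\le k+1$. Thus $\partial\sR_k=\sR_{k+1}$ and $\eta^{-1}\sR_k=\sR_k$.

In a term of $\sR_s$, all the factors but one are bounded by Sobolev's inequality. So, for $K_0$ large and
\[
\varepsilon=\eta^{-K_0}\big(\eta^N+\cN(t_*)^2\big),
\]
the finitely many remainders met below satisfy
\begin{equation}\label{Rem}
\int_0^t\norm{\sR_s}_0^2+[\sR_s]_0^2+\norm{\sR_{s-1}}_0^2+|\sR_{s-1}|_{0,1/2}^2\lesssim\eta^2\varepsilon^2.
\end{equation}
The last term is bounded by the trace theorem in time. We also have $\norm{\sR_s}_0\lesssim\varepsilon$ if the remainder contains no derivative of $\chi$ of order $s+1$. By the equations, $\cN(0)\lesssim\eta^{N-K_0}$, so all initial terms in the estimates below are $\lesssim\varepsilon^2$. We will not mention them again.

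The following lemma is proved in Appendix \ref{App}. We denote by $D$ the material derivative along $u$.

\begin{lemma}\label{Lem-Eq}
There is a conormal derivative $\theta=\mu Zq$ such that, with $\zeta=(q,\db q,\theta)$, the following equations hold in $z\le0$:
\begin{gather}
c^{-2}Dq+\div v=\sP_0(q,v)+\sR_0,\qquad Dv+\nabla q=\sP_0v+\sR_0,\label{Sym}\\
D_0v=\sP_0\zeta+\sP_0v+\eta\sP_1v+\sR_1,\qquad\partial_zv_1=\sP_0\zeta+\sP_1v+\sR_1,\label{Transp}\\
Zq=\theta/\mu,\qquad Z\theta=\cH q-F+\sP_0\zeta+\sR_1,\qquad F=\sP_1v.\label{Wave}
\end{gather}
The coefficients of the vector field $Z$ and of the second order tangential operator $\cH$, and the function $\mu$, are moderate. For $\omega=0$ they reduce to
\[
Z=\partial_z+\eta\sP_1,\qquad\mu=\mu_a=X_z^{-1}+O(\eta),\qquad\cH=X_z(c_a^{-2}\partial_t^2-\Delta_y)+\eta\sP_2.
\]
On $z=0$,
\begin{equation}\label{BC}
q=\eta a\cT\chi+g\chi+\sR_0,\qquad\theta=-\cL\chi+\sP_1\chi+\sR_1,\qquad v=\eta^{-1}\sP_1\chi+\sR_0,
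\end{equation}
where $a,g\in\X$, $a\ge1/C$, $\cT=\partial_t+O(\eta)\cdot\nabla_y$ and $\cL=\partial_t^2-b\Delta_y+O(\eta)\db^2$.
\end{lemma}

We take $K$ large enough that the dependence on $\omega$ changes the coefficients of $D,\nabla,Z,\mu,\cH$ by at most $\eta^2$ in $C^3$. We extend $\cT$ and $\cL$ to $z\le0$ with coefficients independent of $z$. We also use
\[
\cM=\partial_t^2-b^\sharp\Delta_y,
\]
which commutes with $D_0$ and equals $\cL+\eta\sP_2$ on $z=0$. The main quantities are
\begin{align*}
A(t)^2&=\varepsilon^2+\sup_{[0,t]}\big(\norm q_s^2+\norm\theta_{s-1}^2+|\theta|_{s-2,1/2}^2\big)+\eta[q]_s^2+\eta[\theta]_{s-1}^2,\\
B(t)^2&=\varepsilon^2+\int_0^tA^2.
\end{align*}
Both are nondecreasing, and $B\lesssim A$. Our goal is the reverse inequality. From $Zq=\theta/\mu$ and the trace theorem,
\begin{equation}\label{Acoustic}
\norm\zeta_{s-1}+\norm{\partial_zq}_{s-1}+|q|_{s-1,1/2}\lesssim A.
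\end{equation}

\subsection{Estimates on the front}

\begin{lemma}\label{Lem-Front}
We have
\begin{gather}
|\chi|_{s-1,1/2}+\eta^{1/2}[\chi]_s\lesssim B,\label{F1}\\
|\chi|_{s,-1/2}+\eta|\chi|_{s,1/2}+|\cM\chi|_{s-2,1/2}\lesssim A,\label{F2}\\
\eta^3[\chi]_{s+1}^2+\eta[\cM\chi]_{s-1}^2+\eta^2\int_0^t|\chi|_{s+1,-1/2}^2\lesssim A^2.\label{F3}
\end{gather}
\end{lemma}

\begin{proof}
For $|\alpha|\le s-2$, the second relation in \eqref{BC} gives $\cL\db^\alpha\chi=-\db^\alpha\theta+\sP_{s-1}\chi+\sR_{s-1}$. The operator $\cL$ is strictly hyperbolic, uniformly in $\eta$. Its energy estimate in $H^{3/2}\times H^{1/2}$ and Gronwall's lemma yield $|\chi|_{s-1,1/2}\lesssim B$. This bounds in $H^{-1/2}$ every derivative of order $s$ that contains some $\partial_y$. The equation then bounds $\partial_t^s\chi$.

Next, the first two relations in \eqref{BC} can be written
\begin{equation}\label{Front-Alg}
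\eta\partial_t\chi=\sP_0(q,\chi)+\eta^2\sP_1\chi+\sR_0,\qquad\partial_t^2\chi-b\Delta_y\chi=\cM\chi=-\theta+\sP_1\chi+\eta\sP_2\chi+\sR_1.
\end{equation}
We use the first one for derivatives that contain $\partial_t$, and the second one, with the ellipticity of $\Delta_y$, for the others. With \eqref{Acoustic}, this gives $\eta|\chi|_{s,1/2}\lesssim A+\eta^2|\chi|_{s,1/2}$, and \eqref{F2} follows. By interpolation $\eta|\chi|_{s,0}^2\lesssim A^2$, which completes \eqref{F1}.

The same use of \eqref{Front-Alg} in $L^2$ of space and time gives
\[
\eta[\chi]_{s+1}\lesssim[q]_s+[\theta]_{s-1}+[\chi]_s+\eta^2[\chi]_{s+1}+\varepsilon,
\]
hence $\eta[\chi]_{s+1}+[\cM\chi]_{s-1}\lesssim\eta^{-1/2}A$. In the last term of \eqref{F3}, the derivatives that contain some $\partial_y$ are bounded by \eqref{F2}. The equation expresses $\partial_t^{s+1}\chi$ through these, lower order derivatives, $\partial_t^{s-1}\theta$ and $\sR_s$, and $\eta[\theta]_{s-1}\lesssim A$.
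\end{proof}

\subsection{Estimates on the velocity}

The velocity is large, but $V=\cM v$ is better than its other second derivatives.

\begin{lemma}\label{Lem-Vel}
We have $\ \eta\norm v_{s-1}\lesssim B$, $\ \eta^2\norm v_s\lesssim A\ $ and $\ \eta\norm V_{s-2}\lesssim A$.
\end{lemma}

\begin{proof}
On $z=0$, \eqref{BC} gives
\begin{equation}\label{TraceV}
V=\eta^{-1}(\sP_1\cM\chi+\sP_2\chi)+\sR_2.
\end{equation}
By Lemma \ref{Lem-Front}, therefore,
\begin{equation}\label{Traces}
[v]_{s-1}\lesssim\eta^{-3/2}B,\qquad[v]_s\lesssim\eta^{-5/2}A,\qquad[V]_{s-2}\lesssim\eta^{-3/2}A.
\end{equation}
For $|\alpha|\le s-1$ we have $D\db^\alpha v=\sP_{s-1}(v,\zeta)+\sR_s$. The gas enters through $z=0$ at a speed $\lesssim\eta$. The transport estimate thus gives $\norm v_{s-1}^2\lesssim\eta[v]_{s-1}^2+B^2$, which is the first bound.

If $c^{-2}D\dot q+\div\dot v=f_1$ and $D\dot v+\nabla\dot q=f_2$, the usual energy identity in the variables $(t,x,y)$ yields
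\begin{equation}\label{SymEst}
\norm{(\dot q,\dot v)}_0^2\lesssim\varepsilon^2+\int_0^t\big(\norm{(\dot q,\dot v)}_0^2+\norm{f_1}_0\norm{\dot q}_0+\norm{f_2}_0\norm{\dot v}_0\big)+\eta[(\dot q,\dot v)]_0^2+[\dot q]_0[\dot v]_0.
\end{equation}
To compute commutators, we use \eqref{Transp} and the identity
\begin{equation}\label{Div}
\div v=X_z^{-1}\partial_zv_1+O(\eta)\cdot\partial_zv'+\div_yv'+\sR_1,
\end{equation}
in which the remainder is $-X_z^{-1}\nabla_y\chi\cdot\partial_zv'$. For $(\dot q,\dot v)=\db^\alpha(q,v)$ with $|\alpha|\le s$, we find $f_i=\sP_sv+\sP_{s-1}\zeta+\sR_s$. By \eqref{Traces}, the boundary terms in \eqref{SymEst} are $\lesssim\eta^{-4}A^2$. Gronwall's lemma gives the second bound.

Now take $(\dot q,\dot v)=\db^\alpha\cM(q,v)$ with $|\alpha|\le s-2$. The operator $\cM$ commutes with $D_0$, and its commutator with $\partial_z$ is $\eta^{-1}\sP_0\Delta_y$. Hence
\begin{align*}
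f_1&=\eta^{-1}\sP_{s-2}\Delta_yv_1+\sP_sv+\sP_{s-1}\zeta+\sR_s,\\
f_2&=\sP_{s-2}V+\sP_{s-1}v+\eta\sP_sv+\eta^{-1}\sP_{s-1}\zeta+\sR_s.
\end{align*}
We have $b^\sharp\Delta_yv_1=\partial_t^2v_1-V_1$, and \eqref{Transp} gives $\partial_tv_1=D_0v_1+\eta\partial_zv_1=\sP_0(\zeta,v)+\eta\sP_1v+\sR_1$. Using the first two bounds, we obtain
\[
\eta\norm{f_1}_0+\norm{f_2}_0\lesssim\norm V_{s-2}+\eta^{-1}A+\norm{\sR_s}_0.
\]
In \eqref{SymEst}, $f_1$ is only multiplied by $\norm{\dot q}_0\lesssim A$, and the boundary terms are $\lesssim\eta^{-2}A^2$. So $\norm V_{s-2}^2\lesssim\eta^{-2}A^2+\int_0^t\norm V_{s-2}^2$, and the third bound follows.
\end{proof}

To take advantage of the thinness of the layer, we introduce the sum space
$\Y=L^2_{z,y}+L^1_zH^{1/2}_y$. Multiplication by an element of $\X$ is bounded on $\Y$. By the trace theorem,
\begin{equation}\label{Dual}
\Big|\int f_1f_2\,dz\,dy\Big|+\Big|\int f_1\nabla_yf_2\,dz\,dy\Big|\lesssim\norm{f_1}_\Y\norm{f_2}_{H^1_{z,y}}.
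\end{equation}
Let $W$ be the vector whose components are
\[
\db^\alpha v\ \ (|\alpha|\le s-2),\qquad\eta\,\db^\alpha v\ \ (|\alpha|\le s-1),\qquad\db^\alpha V\ \ (|\alpha|\le s-3).
\]

\begin{lemma}\label{Lem-W}
We have $D_0W=\sP_0W+f$ with $\int_0^t\norm f_0^2\lesssim B^2$. Moreover,
\[
\norm W_\Y+\eta\norm W_0\lesssim B,\qquad\eta\norm W_1+\eta|W|_{0,1/2}\lesssim A.
\]
\end{lemma}

\begin{proof}
The operators defining $W$ commute with $D_0$. Applying them to \eqref{Transp} gives the equation, with
$f=\sP_{s-1}\zeta+\eta^2\sP_sv+\eta\sP_{s-2}V+\sR_s$.
The bounds on $f$, $\norm W_0$ and $\norm W_1$ follow from Lemma \ref{Lem-Vel}. On $z=0$, \eqref{BC} and \eqref{TraceV} give
\[
\eta W=\sP_{s-1}\chi+\eta\sP_s\chi+\sP_{s-2}\cM\chi+\sR_{s-1},
\]
so $\eta|W|_{0,1/2}\lesssim A$ by Lemma \ref{Lem-Front}. Finally, we integrate along the characteristics of $D_0$. The boundary value contributes $W(t+z/\eta,0,y)$ on $-\eta t\le z\le0$. The norm of this function in $L^1_zH^{1/2}_y$ is $\eta\int_0^t|W|_{0,1/2}\lesssim B$. Translations towards negative $z$ are bounded on $\Y$, so $\norm W_\Y\lesssim B+\int_0^t\norm W_\Y$, and Gronwall's lemma applies.
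\end{proof}

\subsection{Corrected acoustic unknowns}

The source $F=\sP_1v$ in \eqref{Wave} is too large to be estimated directly. We remove its worst part by means of the following consequence of \eqref{Transp}: for any operator $P=\sP_k$,
\begin{equation}\label{Osc}
\eta Z(Pv)=\partial_t(Pv)+\sP_k(v,\zeta)+\eta\sP_{k+1}v+\sR_{k+1}.
\end{equation}
Let $(S,k_S)$ be either $(\partial_t^2,1)$ or $(\Delta_y,1/b^\sharp)$. The operator $S-k_S\partial_t^2$ is then $0$ or $-k_S\cM$, so
\begin{equation}\label{Split}
SF-k_S\partial_t^2F=\sP_1V+\sP_2v.
\end{equation}
We set
\[
q_S=Sq+\eta^2k_SF/\mu_a,\qquad\theta_S=S\theta+\eta k_S\partial_tF.
\]
Applying $S$ to \eqref{Wave}, and \eqref{Osc} to the two corrections, we get
\begin{align*}
Zq_S&=\theta_S/\mu+\sP_1\zeta+\eta\sP_1v+\eta^2\sP_2v+\sR_2,\\
Z\theta_S&=\cH q_S-(SF-k_S\partial_t^2F)+\sP_2v+\eta\sP_3v+\sP_2\zeta+\sR_3.
\end{align*}
From now on, $(Q,\Theta)=\db^\alpha(q_S,\theta_S)$ with $|\alpha|\le s-4$. By \eqref{Split},
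\begin{equation}\label{QTheta}
ZQ=\Theta/\mu+F_1,\qquad Z\Theta=\cH Q+F_2+F_3,
\end{equation}
where
\[
F_1=\sP_{s-3}\zeta+\eta\sP_{s-3}v+\eta^2\sP_{s-2}v+\sR_{s-2},\qquad F_2=\sP_{s-2}\zeta+\sR_{s-1},\qquad F_3=\sP_0W.
\]
Lemma \ref{Lem-Vel} and an integration in time give
\begin{equation}\label{Sources}
\int_0^t\big(\norm{F_1}_2^2+\norm{F_2}_1^2\big)+\norm{F_1}_1^2+\norm{F_2}_0^2\lesssim B^2.
\end{equation}

We measure such pairs by
\[
I(Q,\Theta)=\norm Q_2^2+\norm\Theta_1^2+|\Theta|_{0,1/2}^2+\eta[Q]_2^2+\eta[\Theta]_1^2.
\]
The difference $(Q,\Theta)-\db^\alpha S(q,\theta)$ has the form $(\eta^2\sP_{s-3}v,\ \eta\sP_{s-2}v)$. On $z=0$ it equals $(\eta\sP_{s-2}\chi+\sR_{s-3},\ \sP_{s-1}\chi+\sR_{s-2})$. Hence \eqref{F1} and Lemma \ref{Lem-Vel} give
\begin{equation}\label{Corrector}
I\big((Q,\Theta)-\db^\alpha S(q,\theta)\big)\lesssim B^2.
\end{equation}
In particular, using \eqref{QTheta} and integrating in time,
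\begin{equation}\label{Apriori}
I(Q,\Theta)+\norm{\partial_zQ}_1^2+|Q|_{1,1/2}^2\lesssim A^2,\qquad\norm Q_1+\norm\Theta_0\lesssim B.
\end{equation}

It remains to find the boundary condition. With $\Phi=\db^\alpha S\chi$, \eqref{BC} gives on $z=0$
\[
Q=\eta a\cT\Phi+g\Phi+\sP_{s-3}\chi+\eta\sP_{s-2}\chi+\sR_{s-2},\qquad\Theta=-\cL\Phi+\sP_{s-1}\chi+\sR_{s-1}.
\]
We apply $\cL$ to the first identity and $\eta a\cT+g$ to the second, and add the results:
\begin{equation}\label{BCQ}
\cL Q+\eta a\cT\Theta+g\Theta=G+\sR_s,\qquad G=\sP_{s-1}\chi+\eta\sP_s\chi.
\end{equation}
By Lemma \ref{Lem-Front} and \eqref{Apriori},
\begin{equation}\label{EstG}
|G|_{0,-1/2}\lesssim B+\eta A,\qquad\int_0^t|G|_{1,-1/2}^2\lesssim A^2,\qquad[\cL Q]_0\lesssim A.
\end{equation}

\subsection{The acoustic energy estimate}

\begin{proposition}\label{Prop-Energy}
We have $I(Q,\Theta)\lesssim\cE:=AB+\eta A^2$.
\end{proposition}

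\begin{proof}
We write $\iint$ for integrals over $(0,t)\times\{z<0\}$, and $\int_\Gamma$ for integrals over $(0,t)\times\{z=0\}$. The sign $\simeq$ means equality up to an error $\lesssim\cE$. Recall that $B^2\lesssim\cE$.

\medskip\noindent
{\it The multiplier.} We integrate $Z(\cT\Theta\,\cL Q)$. The coefficients of $\cT$ and $\cL$ do not depend on $z$, so their commutators with $Z$ are tangential and have bounded coefficients. The coefficient of $\partial_t$ in $Z$ is $\lesssim\eta$. By \eqref{QTheta} and \eqref{Sources},
\begin{equation}\label{Identity}
\int_\Gamma\cT\Theta\,\cL Q\simeq\iint\cT\cH Q\,\cL Q+\iint\mu^{-1}\cT\Theta\,\cL\Theta+\iint\cT F_3\,\cL Q.
\end{equation}
The product of a derivative of order $k+1$ and a derivative of order $k$ of the same function is the divergence of a quadratic form in its derivatives of order $k$. Therefore, in the first two integrals on the right, the parts of size $\eta$ of the coefficients contribute $\lesssim\cE$. For the main parts, integration by parts in $(t,y)$ shows that the sum of these two integrals is $\simeq E(t)$, where
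\[
E=\frac12\int X_z\Big(\frac{(Q_{tt}-b\Delta_yQ)^2}{c_a^2}+\Big(1-\frac b{c_a^2}\Big)\big(b|\Delta_yQ|^2+|\nabla_yQ_t|^2\big)+\Theta_t^2+b|\nabla_y\Theta|^2\Big)dz\,dy.
\]
Since $\gamma>1$, \eqref{Subsonic} and \eqref{Apriori} give $\norm Q_2^2+\norm\Theta_1^2\lesssim E+B^2$.

\medskip\noindent
{\it The source in the layer.} We first show that
\begin{equation}\label{Pairing}
\iint H\,\db^2Q\simeq0\qquad\text{for every }H=\sP_0W.
\end{equation}
By \eqref{Apriori}, $\norm{\db Q}_{H^1_{z,y}}\lesssim A$. If one of the two derivatives is in $y$, \eqref{Pairing} follows from \eqref{Dual} and Lemma \ref{Lem-W}. Otherwise we write $Q_{tt}=D_0Q_t+\eta\partial_zQ_t$ and integrate $D_0$ by parts. This gives the bound
\[
A\norm{H(t)}_\Y+A\int_0^t\big(\norm{D_0H}_\Y+\eta|H|_{0,0}+\eta\norm H_0\big)\lesssim AB,
\]
again by Lemma \ref{Lem-W}. So \eqref{Pairing} holds.

Since $\cT=D_0+\eta\partial_z+\eta\sP_1$, the same lemma gives
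\[
\cT F_3=\sP_0W+\sP_0f+\eta\sP_1W+\eta\partial_zF_3.
\]
We multiply by $\cL Q$ and integrate. The first term is handled by \eqref{Pairing}, and the next two contribute $\lesssim B^2$. For the last one,
\[
\eta\iint\partial_zF_3\,\cL Q=\eta\int_\Gamma F_3\,\cL Q-\eta\iint F_3\,\cL\partial_zQ.
\]
The boundary term is at most $\eta[F_3]_0[\cL Q]_0\lesssim AB$. After one tangential integration by parts, the other term is bounded by $\eta\norm{F_3(t)}_0A+\int_0^t\eta\norm{F_3}_1A\lesssim AB$. The last integral in \eqref{Identity} is thus $\simeq0$.

\medskip\noindent
{\it The boundary term.} By \eqref{QTheta} and Lemma \ref{Lem-W}, $\partial_z\Theta=g_1+g_2$ with
\[
\norm{g_1}_0\lesssim\norm Q_2+\norm\Theta_1+B,\qquad\norm{g_2}_{L^1_zH^{1/2}_y}\lesssim B.
\]
We integrate $\partial_z\norm\Theta_{H^\sigma_y}^2$ in $z$, for $\sigma=0$ and $\sigma=1/2$, take the supremum over $z$, and use Young's inequality. This yields
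\begin{equation}\label{TraceTheta}
|\Theta|_{0,0}^2\lesssim AB,\qquad|\Theta|_{0,1/2}^2\lesssim\norm Q_2^2+\norm\Theta_1^2+B^2.
\end{equation}
Now insert \eqref{BCQ} in the left-hand side of \eqref{Identity}. The term $g\Theta\cT\Theta=\frac12g\cT(\Theta^2)$ has an integral $\simeq0$, by \eqref{TraceTheta}. So does $G\,\cT\Theta$, by an integration by parts, \eqref{EstG} and the bound $|\Theta|_{0,1/2}\lesssim A$. So does $\sR_s\cT\Theta$, by \eqref{Rem}. Only $-\eta\int_\Gamma a|\cT\Theta|^2$ remains. Combining this with \eqref{TraceTheta}, we have proved that
\begin{equation}\label{Interior}
\norm Q_2^2+\norm\Theta_1^2+|\Theta|_{0,1/2}^2+\eta[\Theta_t]_0^2\lesssim\cE.
\end{equation}

\medskip\noindent
{\it The remaining traces.} Let $(\dot Q,\dot\Theta)$ be a first order tangential derivative of $(Q,\Theta)$, and let $\mathfrak h$ be the quadratic form with the same coefficients as $\mu\cH$. We integrate $\eta Z\big(\dot\Theta^2+\mathfrak h(\db\dot Q,\db\dot Q)\big)$ and use \eqref{QTheta}. The terms of highest order, $2\dot\Theta\cH\dot Q+2\mu^{-1}\mathfrak h(\db\dot Q,\db\dot\Theta)$, form a tangential divergence up to lower order terms. The coefficients of $\eta Z\mathfrak h$ are bounded, and $\eta\norm{F_3}_1\lesssim A$. Hence
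\begin{equation}\label{Rellich}
\eta\int_\Gamma\big(\dot\Theta^2+c_a^{-2}\dot Q_t^2-|\nabla_y\dot Q|^2\big)\simeq0.
\end{equation}
Two integrations by parts and the bound $|Q|_{1,1/2}\lesssim A$ also give
\begin{equation}\label{Mixed}
\eta\int_\Gamma|\nabla_yQ_t|^2\simeq\eta\int_\Gamma Q_{tt}\Delta_yQ=\eta\int_\Gamma b^{-1}Q_{tt}(Q_{tt}-\cM Q).
\end{equation}
Here $\eta[\cM Q]_0^2\lesssim\eta A^2$, by \eqref{EstG} and \eqref{Apriori}. We take $(\dot Q,\dot\Theta)=(Q_t,\Theta_t)$ in \eqref{Rellich} and use \eqref{Interior} and \eqref{Mixed}. Since $b^{-1}-c_a^{-2}\ge1/C$, we obtain $\eta[Q_{tt}]_0^2\lesssim\cE$. The bound on $\cM Q$ then controls $\Delta_yQ$, and \eqref{Mixed} controls $\nabla_yQ_t$. Thus $\eta[Q]_2^2\lesssim\cE$. Finally, \eqref{Rellich} for the derivatives in $y$ gives $\eta[\Theta]_1^2\lesssim\cE$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm-Stab}}

By Proposition \ref{Prop-Energy} and \eqref{Corrector}, $I(\db^\alpha S(q,\theta))\lesssim\cE$ for $|\alpha|\le s-4$ and $S\in\{\partial_t^2,\Delta_y\}$. A tangential derivative of order at least $3$ contains either $\partial_t^2$ or two derivatives in $y$. By the ellipticity of $\Delta_y$, the highest order terms of $A^2$ are therefore $\lesssim\cE$. The lower order terms are $\lesssim B^2$, by integration in time. Hence
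\[
A^2\lesssim AB+\eta A^2.
\]
For small $\eta$, this gives $A^2\lesssim\varepsilon^2+\int_0^tA^2$, and so $A\lesssim\varepsilon$.

Lemmas \ref{Lem-Front} and \ref{Lem-Vel} and \eqref{Traces} now bound all the tangential derivatives in $\cN$ by $C\eta^{-3}\varepsilon$. In \eqref{Sym}, the matrix multiplying $\partial_z(q,v)$ is, for $\omega=0$,
\[
\begin{pmatrix}-\eta c_a^{-2}&(\nabla z)^{\mathsf T}\\ \nabla z&-\eta\,\mathrm{Id}\end{pmatrix},\qquad|\nabla z|\ge1/C.
\]
Its inverse belongs to $\eta^{-1}\X$. Thus $\partial_z(q,v)=\eta^{-1}\sP_1(q,v)+\sR_1$, with no second derivative of $\chi$ in the remainder. An induction on the number of derivatives in $z$ gives $\cN(t_*)\lesssim\eta^{-K_1}\varepsilon$, where $K_1$ depends only on $s$. The theorem follows for $K\ge K_0+K_1$ large enough. \qed

\section{Proof of the main results}\label{Sec-Proof}

\subsection{Proof of Theorem \ref{Thm-Sweep}}

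We use the following form of the local theory of shock fronts. Local existence and the stability criterion are due to Majda \cite{Majda}. For the continuation principle, see M\'etivier \cite[Section 4]{Metivier}, and also \cite[Chapters 10 and 11]{FrancheteauMetivier}. By finite speed of propagation, these results apply to data that are periodic in $y$. With the notation of \eqref{RH}, a Lax shock of \eqref{Euler} is uniformly stable when $U(w-U)<c(\rho)^2$.

\begin{theorem}[Majda, M\'etivier]\label{Thm-MM}
There is an integer $m_0=m_0(d)$ with the following property. Consider initial data with positive density that are smooth on each side of $\{x=0\}$, periodic in $y$, constant on each side for large $|x|$, and equal near $x=0$ to a uniformly stable planar Lax shock. Then there is a unique piecewise smooth solution with one front $x=\varphi(t,y)$, on a maximal interval $[0,t^*)$. If $t^*<\infty$, then one of the following happens on $[0,t^*)$: the derivatives of order at most $m_0$ of $\varphi$ or of the two states are unbounded; the density is not bounded away from zero; or the traces on the front leave every compact set of uniformly stable Lax shocks.
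\end{theorem}

Fix $s\ge\max(10,m_0+3)$, take $K$ from Theorem \ref{Thm-Stab}, and let $N=2K+2$. We apply Theorem \ref{Thm-MM} to the data $(\rho_a,u_a)(0)$ for $x<0$ and $(\rho_-,u_-)(0)$ for $x>0$. This is allowed by items 3 and 4 of Proposition \ref{Prop-Approx}. The upstream flow is supersonic relative to the front, so the solution to the right of the front is $(\rho_-,u_-)$.

For small $\eta$ we have $\cN(0)<\eta^{K+1}$. As long as $\cN\le\eta^{K+1}$, Theorem \ref{Thm-Stab} gives $\cN\le C\eta^{K+2}\le\frac12\eta^{K+1}$. By continuity, this bound holds for all $t<t^*$ with $t\le t_1$. It controls the derivatives of order at most $m_0$ and keeps the density away from zero. It also keeps the shock in a compact set on which $U\lesssim\eta$ and $Uw/c^2\le\gamma^{-1}+C\eta<1$. Therefore $t^*>t_1$.

We now return to the original variables \eqref{Scaling}. At $t=0$, the domain $\Omega$ lies in $\{x>3/\eta\}$, so the solution starts from $(\rho_0,u_0)$ there. By item 3 of Proposition \ref{Prop-Approx} and finite speed of propagation, the solution is constant in $\{0\le t\le t_1,\ x\le-C\}$, with $C$ independent of $\eta$. For $t_1-\frac12\le t\le t_1$, the domain lies in $\{x\le-1/(2\eta)\}$, and hence in this region. In the original variables, the constant state has a sound speed at least $\eta^{1-\gamma}/C$ and a velocity $\eta^{-\gamma}(e_1+O(\eta))$. It is reached before the time $\eta^\gamma t_1$. We choose $\eta$ small and keep this state until time $T$. \qed

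\subsection{Proof of Theorem \ref{Thm-Main}}

Write $\overline u=|\overline u|\,\overline e$, where $\overline e$ is a unit vector such that, after a translation, $\Omega\subset\{0\le x\cdot\overline e\le L_0\}$. Let $\Lambda$ be large. By Theorem \ref{Thm-Sweep}, we reach in time $1/\Lambda$ a constant state $(\rho_1,u_1)$ with $|u_1|\ge\Lambda$. We may also require its sound speed $c_1>\overline c$ to be so large that
\[
u_2=\Big(|\overline u|+\frac{2(c_1-\overline c)}{\gamma-1}\Big)\overline e\quad\text{satisfies}\quad|u_2|\ge\Lambda.
\]

\medskip\noindent
{\it From $(\rho_1,u_1)$ to $(\rho_1,u_2)$.} Let $u^{(0)}$ and $u^{(1)}$ be two velocities such that the line through them is at a distance $\delta\ge\Lambda$ from the origin. Let $\delta\nu$ be the point of this line closest to the origin. For any smooth function $\sigma$ that increases from $0$ to $1$ on a short interval,
\[
\rho=\rho_1,\qquad u=u^{(0)}+\sigma(\delta t-x\cdot\nu)\,(u^{(1)}-u^{(0)})
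\]
solves \eqref{Euler}. This shear wave changes $u^{(0)}$ into $u^{(1)}$ in $\Omega$, in any time larger than $\operatorname{diam}(\Omega)/\Lambda$.

Four such waves join $u_1$ to $u_2$. Indeed, from $u_i$ we can move orthogonally to $u_i$ up to a very large sphere centred at the origin, and two points of this sphere are joined by two chords that each subtend an angle at most $\pi/2$. This step takes a time less than $5\operatorname{diam}(\Omega)/\Lambda$.

\medskip\noindent
{\it From $(\rho_1,u_2)$ to the target.} We use a simple wave that depends on $t$ and $r=x\cdot\overline e$, with $u=\big(|\overline u|+\frac2{\gamma-1}(c-\overline c)\big)\overline e$. The Euler equations reduce to $\partial_t\lambda+\lambda\partial_r\lambda=0$ for $\lambda=u\cdot\overline e+c$. At $r=0$ we prescribe a smooth function $\lambda_0(t)$ that decreases from $|u_2|+c_1$ to $|\overline u|+\overline c$ within a time $1/\Lambda$, and is constant before and after. For each $r\ge0$, the map $t_0\mapsto t_0+r/\lambda_0(t_0)$ is a diffeomorphism of $\R$. So the method of characteristics gives a smooth solution, which equals the target on $0\le r\le L_0$ after a time $1/\Lambda+L_0/(|\overline u|+\overline c)$.

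By \eqref{Time}, the total time is less than $T$ if $\Lambda$ is large. Successive pieces are joined during intervals on which the state in $\Omega$ is constant, so the only singularity is the shock of the first step. \qed

\subsection{Proof of Proposition \ref{Prop-Time}}

Suppose that $T<L_0/(\max(|\overline u|,\overline c)+\overline c)$. The convex hull of a point $x_0$ and of the ball $\overline B(x_0+T\overline u,\overline cT)$ lies in a ball of diameter $T(\max(|\overline u|,\overline c)+\overline c)$. So we can choose $x_0$ such that the cone $\{0\le t\le T,\ |x-x_0-t\overline u|\le\overline ct\}$ lies in $[0,T]\times\Omega$. We show that the initial state equals the target at $x_0$, which is a contradiction.

Take $c_*>\overline c$ close to $\overline c$ and $\delta>0$ small. For $c_*\delta<\sigma\le c_*(T+\delta)$, the sets
\[
K_\sigma=\Big\{t\le T,\ \ c_*(t+\delta)\ge\sqrt{|x-x_0-t\overline u|^2+\sigma^2}\Big\}
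\]
are compact subsets of $(0,T]\times\Omega$. Their lower boundaries are spacelike for the target state. Consider the set of $\sigma$ such that $K_\sigma$ does not meet the shock and the solution equals the target on $K_\sigma$. It contains $c_*(T+\delta)$. It is open, by backward uniqueness for smooth solutions in lens-shaped domains.

It is also closed. Otherwise the shock would touch the lower boundary of some $K_\sigma$ tangentially, with the target state on its future side. The gas would then cross the shock towards that side at a supersonic relative speed, contrary to the Lax condition. So every $\sigma$ belongs to this set, and we let $\sigma\to c_*\delta$. \qed

\section{Further comments}\label{Sec-Further}

\noindent{\bf General vorticity when $d=3$ and $\gamma<2$.} We do not know whether \eqref{H} can be removed. In the variables \eqref{Scaling}, the transverse velocity of the initial gas has size $\eta^{\gamma-1}$ and is packed into a layer of thickness $\eta$. The resulting shear, of size $\eta^{\gamma-2}$, is unbounded when $\gamma<2$. Bending the front cancels only the gradient part of this velocity. We expect the rest to cause a Kelvin-Helmholtz instability, so a different construction is probably needed.

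\smallskip
\noindent{\bf Other gas laws.} The proof uses two features of the pressure law: the compression ratio is unbounded along the shock curve, and $b/c^2$ stays away from $1$. The second fails for $\gamma=1$. The first fails for the non-isentropic equations of an ideal gas. Both cases remain open.

\smallskip
\noindent{\bf Viscosity and walls.} Our results concern the inviscid system only. It would be interesting to know whether the Navier-Stokes system of \cite{EGG} can follow the trajectories built here, with controls that stay bounded as the viscosity vanishes. This would require the multidimensional stability of very strong viscous shock profiles. Controlling only a part of the boundary is another open question, since the shock would then be reflected by the walls.

\appendix
\section{Computation of the equations of the perturbation}\label{App}

We prove Lemma \ref{Lem-Eq}. In the coordinates \eqref{Coord}, a function of the approximate solution is evaluated at $x=X+\chi$. It equals its value at $x=X$ plus $\chi$ times a moderate function. For the error in the Euler equations we expand to second order in $\chi$. The first two terms carry the factor $\eta^N$, so this error is an $\sR_0$.

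\medskip\noindent
{\it The first order system.} The Euler equations read $Dh+(\gamma-1)h\div u=0$ and $Du+\nabla h=0$. Subtracting the approximate equations, we get
\begin{equation}\label{A1}
c^{-2}Dq+\div v=-c^{-2}\big(v\cdot\nabla h_a+(\gamma-1)q\div u_a\big)+\sR_0,\qquad Dv+\nabla q=-(v\cdot\nabla)u_a+\sR_0.
\end{equation}
This is \eqref{Sym}. Up to moderate coefficients that vanish for $\omega=0$,
\[
D=D_0+u_a'\cdot\nabla_y,\qquad\nabla=X_z^{-1}(1,-\eta\nabla_YX)\,\partial_z+(0,\nabla_y).
\]
This gives \eqref{Div}, and then \eqref{Transp}, since $\nabla q=\sP_0\zeta+\sR_1$ for the function $\theta$ defined below. It also shows that the transverse components of $\nabla$, applied to $u_a$, give $O(\eta)$.

\medskip\noindent
{\it The wave equation.} We apply $D$ to the first equation of \eqref{A1} and subtract the divergence of the second. By item 1 of Proposition \ref{Prop-Approx},
\[
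D(c^{-2}Dq)-\Delta q=2\sum_{i,j}\nabla_iu_{a,j}\nabla_jv_i+\sP_0(v,\zeta)+\sR_1.
\]
In the sum, $\partial_zv'$ always has a coefficient $O(\eta)$. By \eqref{Transp} and the identity $\eta\partial_z=\partial_t-D_0$, the right-hand side is therefore $\sP_1v+\sP_0\zeta+\sR_1$.

Let $(x^i)=(t,z,y)$ and $g^{ij}=X_z(c^{-2}Dx^iDx^j-\nabla x^i\cdot\nabla x^j)$. With summation over repeated indices, the left-hand side equals $X_z^{-1}\partial_i(g^{ij}\partial_jq)-c^{-2}(\div u)Dq$. Let $k,l$ range over the tangential variables, and set
\[
\mu=-g^{zz},\qquad Z=\partial_z-\mu^{-1}g^{zk}\partial_k,\qquad\theta=\mu Zq,\qquad\cH=(g^{kl}+\mu^{-1}g^{zk}g^{zl})\partial_k\partial_l.
\]
Then $\partial_i(g^{ij}\partial_jq)=-Z\theta+\cH q+\sP_0\zeta+\sR_1$, because only tangential derivatives fall on the coefficients. This proves \eqref{Wave}. For $\omega=0$ we have $g^{zk}=O(\eta)$ and $\mu=X_z^{-1}+O(\eta^2)$, which gives the stated forms of $Z$, $\mu$ and $\cH$.

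\medskip\noindent
{\it The boundary values of $q$ and $v$.} We linearize \eqref{RH} at $\varphi_a$, and denote by $\delta$ the first variation in the direction $\chi$. The quadratic terms and the errors are $\sR_0$. From now on, $n$, $w$ and $U$ refer to $\varphi_a$. We have $\nabla_y\varphi_a=O(\eta)$, $U=O(\eta)$, and
\[
\delta(\eta^{-2}\rho_-)=\eta\sP_0\chi,\qquad\delta u_-=\eta\sP_0\chi,\qquad n\cdot\delta n=0,\qquad\delta n'=-\nabla_y\chi+\eta^2\sP_1\chi.
\]
Differentiating the definition of $w$ gives
\[
\delta w=\langle\nabla\varphi_a\rangle^{-1}\cT\chi+\eta\sP_0\chi,\qquad\cT=\partial_t+(u_-'+wn')\cdot\nabla_y,
\]
where $u_-'+wn'=u_\Gamma'+Un'=O(\eta)$. The downstream enthalpy is a smooth function of $(\eta^{-2}\rho_-,\eta w)$, whose derivative in the second variable is bounded below by a positive constant. Hence $\delta h=\eta a\cT\chi+\eta\sP_0\chi$ with $a\ge1/C$, and $\delta U=\eta^2\sP_1\chi$. Moreover,
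\[
\delta u=\delta u_-+(\delta w-\delta U)n+(w-U)\delta n.
\]
On $z=0$ we have $q=\delta h-\chi\partial_xh_a+\sR_0$ and $v=\delta u-\chi\partial_xu_a+\sR_0$. This gives the first and third relations in \eqref{BC}, and more precisely
\begin{equation}\label{A2}
n\cdot v=\partial_t\chi+\eta\sP_1\chi+\sP_0\chi+\sR_0,\qquad v'=-w\nabla_y\chi+\eta\sP_1\chi+\sP_0\chi+\sR_0.
\end{equation}
In particular, $v_1=\sP_1\chi+\sR_0$.

\medskip\noindent
{\it The boundary value of $\theta$.} The following identities hold on $z=0$, modulo $\sR_1$. For the approximate solution, $\nabla z=Jn$ with $J=\langle\nabla\varphi_a\rangle/X_z$, and $UJ=\eta+O(\eta^N)$ by \eqref{LagrBC}. Thus $\div v=Jn\cdot\partial_zv+\div_yv'$, and the first equation of \eqref{A1}, multiplied by $U$, gives
\[
\eta\,n\cdot\partial_zv=-U\div_yv'-Uc_a^{-2}Dq+\sP_1\chi.
\]
The normal component of the second equation of \eqref{A1} is
\[
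n\cdot\nabla q=\eta\,n\cdot\partial_zv-(\partial_t+u_a'\cdot\nabla_y)(n\cdot v)+\sP_1\chi.
\]
Here we used that the large component $v'$ is multiplied only by $\db n$ or by transverse derivatives of $u_a$, which are $O(\eta)$. Next, $n\cdot\nabla q+Uc_a^{-2}Dq=(1+O(\eta))\theta+\eta\sP_1q$, and $\eta\sP_1q=\eta\sP_2\chi$ by the first relation in \eqref{BC}. Combining these identities with \eqref{A2}, we obtain
\[
(1+O(\eta))\,\theta=-\partial_t^2\chi+Uw\,\Delta_y\chi+\eta\sP_2\chi+\sP_1\chi+\sR_1.
\]
Since $b=Uw$, this is the second relation in \eqref{BC}. \qed

\end{document}
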